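\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Weak type bounds in normed spaces]{Weak type bounds for the centered maximal operator in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centered maximal operator associated to Lebesgue measure and to any unconditional norm on $\R^d$ has weak type $(1,1)$ constant at most $Cd$, with $C$ absolute. For such norms, this removes the logarithm from the $O(d\log d)$ bound of Stein and Str\"omberg. The same holds for uniformly convex norms of power type, with $C$ depending only on the modulus of convexity.

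In the opposite direction, we show that for each fixed $q\in(2,\infty)$, the constants associated to $\ell_q$ balls are at least $d^{1/6-o(1)}$. Thus, polynomial growth occurs even for smooth, uniformly convex balls.
\end{abstract}

\maketitle

\section{Introduction}

Given a norm $\|\cdot\|$ on $\R^d$ with closed unit ball $B$, the centered maximal operator associated to Lebesgue measure is
$$
Mf(x):=\sup_{r>0}\frac{1}{|rB|}\int_{x+rB}|f|.
$$
We denote its weak type $(1,1)$ constant by $\Lambda(\R^d,\|\cdot\|):=\|M\|_{L^1\to L^{1,\infty}}$. J. M. Aldaz showed in \cite{Al2} that when Lebesgue measure is replaced by the worst possible measure, the constant equals the strict Hadwiger number of the norm, which is exponential in $d$ for both cubes and euclidean balls. For Lebesgue measure itself the constants are far smaller, and much less is known about them.

In 1983, E. M. Stein and J.-O. Str\"omberg \cite{StSt} proved that $\Lambda=O(d\log d)$ for every norm, and that $\Lambda=O(d)$ for the euclidean norm. The euclidean bound has recently been lowered to $O(\sqrt d\log d)$ in \cite{SpSt}, and to $O(\log\log d)$ in the preprint \cite{WYZZZ}. These euclidean results rest on the heat semigroup. We know of no improvement of the $O(d\log d)$ bound in the literature for other norms, even for $\ell_q$ with $q\ne2$. Moreover, A. Naor and T. Tao \cite{NaTa} showed that $d\log d$ is the optimal order for Ahlfors-David $d$-regular metric measure spaces, so any improvement must use more than the growth of volumes. Here we remove the logarithm for two large classes of norms.

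\begin{definition}
A norm on $\R^d$ is {\em unconditional} if, in some basis, all changes of sign of the coordinates are isometries. It is {\em uniformly convex of power type} $s\ge2$, with constant $a\in(0,1/4]$, if
$$
\|(x+y)/2\|\le1-a\|x-y\|^s\qquad\text{for all }x,y\in B.
$$
\end{definition}

The first class contains all $\ell_q$, Orlicz and Lorentz norms. For $1<q<\infty$, the second contains the finite dimensional subspaces of $L^q$ and of the Schatten class $S_q$, with $a$ and $s$ depending only on $q$, cf. \cite{BaCaLi}. Our first main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that
$$
\Lambda(\R^d,\|\cdot\|)\le Cd
$$
for every $d$ and every unconditional norm on $\R^d$. The same bound holds for norms that are uniformly convex of power type $s$ with constant $a$, with $C$ depending only on $a$ and $s$.
\end{theorem}

The bound $d\log d$ arises because there are $\log d$ relevant dyadic scales, each containing about $d$ essentially different radii. We show that a given portion of the mass of $f$ can make full use of these $d$ radii in only boundedly many scales. Once that portion has been spread out at some scale, its averages at much larger scales depend slowly on the radius.

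Regarding lower bounds, Aldaz proved in \cite{Al1} that the constants associated to cubes are unbounded. The rate was improved by G. Aubrun \cite{Au}, and then to $cd^{1/4}$ by A. S. Iakovlev and Str\"omberg \cite{IaSt}. These arguments count lattice points in cubes, and we have not found in the literature any unbounded lower estimate for $\ell_q$ balls with $q$ fixed and finite. Recall that their $L^p$ bounds, $p>1$, are independent of $d$, by a theorem of D. M\"uller \cite{Mu}; see \cite{DeGuMa} for a survey. Our second main result shows that the endpoint estimate fails at a polynomial rate as soon as $q>2$.

\begin{theorem}\label{lower}
Let $2<q<\infty$ and $\alpha<1/6$. There is a $c=c(q,\alpha)>0$ such that for every $d$,
$$
\Lambda(\R^d,\|\cdot\|_q)\ge c\,d^{\alpha}.
$$
\end{theorem}

Aldaz and J. L. Varona asked in \cite{AlVa} whether the constants for the different $\ell_q$ norms coincide, and noted that their comparability would extend the $O(d)$ bound to all $q$. Theorem \ref{main} gives this extension, while Theorem \ref{lower}, together with the euclidean bound of \cite{WYZZZ}, shows that the constants are not comparable.

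The test functions for Theorem \ref{lower} are built on sparse random graphs. Their averages are likelihood ratios of a labelled stochastic block model (cf. \cite{HeLeMa}), tuned so that it stays nearly critical over a whole interval of radii. Second moments and cycle counts were used for block models by E. Mossel, J. Neeman and A. Sly \cite{MoNeSl}, and signed cycles appear, for instance, in \cite{BaMa}. We borrow these tools, and prove the estimates that we need.

We do not remove the logarithm for arbitrary norms (cf. Question \ref{quest}), nor do we determine the exact exponent for $\ell_q$ balls.

\section{Definitions and general results}

Since $\Lambda\le3^d$ by the Vitali covering lemma, in this section and the next we assume that $d\ge4$. Note that $\Lambda$ does not change under invertible linear changes of variables. We shall use the following special case of the localization theorem of \cite{NaTa}: if $M_{[1,d]}$ denotes the maximal operator with radii restricted to $[1,d]$, then for some absolute constant $C$,
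\begin{equation}\label{NT}
\Lambda(\R^d,\|\cdot\|)\le C\left(1+\|M_{[1,d]}\|_{L^1\to L^{1,\infty}}\right).
\end{equation}

It is convenient to replace $\1_B$ by a Lipschitz kernel. Set $V(z):=\|z\|^d$ and
$$
k:=\frac{1}{|B|(1+V)^2},\qquad W:=-\log k,\qquad\varphi:=\frac{V-1}{V+1}.
$$
Then $k$ is a probability density, $\1_B/|B|\le4k$, and $|\varphi|\le1$. Direct differentiation shows that $W$ is $2d$-Lipschitz with respect to $\|\cdot\|$, and that almost everywhere,
\begin{equation}\label{der}
\dv(zk)=-d\,\varphi k,\qquad\nabla(\varphi k)=-\frac{V-2}{V+1}\,k\,\nabla W.
\end{equation}

From now on, $Z$ denotes a random vector with density $k$. We can write $Z=RU$, where $U$ is uniformly distributed on $B$, $R>0$ is independent of $U$, and $R^d$ has density $2w(1+w)^{-3}$ on $(0,\infty)$. Observe that $\PP(\|Z\|>w)=(1+w^d)^{-1}$, $\E\|U\|=d/(d+1)$ and $\E R^{-d}=1$. It follows that
\begin{equation}\label{mom}
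\E\|Z\|\le\E R\le2,\qquad\E R^{-1}\le1,\qquad\E R^{-2}\le1.
\end{equation}

The next definition describes densities that become bounded after their mass is moved a short distance.

\begin{definition}\label{diffuse}
A probability density $g$ on $\R^d$ is {\em $(A,\varepsilon)$-diffuse} if there is a pair of random vectors $(Y,H)$ such that $Y$ has density $g$, $Y+H$ has a density bounded by $A$, and for every norm $N$ on $\R^d$,
$$
\E(N(H)\mid Y)\le\varepsilon\,\E N(Z)\qquad\text{almost surely.}
$$
We say that $(\R^d,\|\cdot\|)$ has the {\em cancellation property} with constants $C_0,\gamma>0$, if for all $A>0$, all $\varepsilon\in[d^{-1/2},1]$, and all $(A,\varepsilon)$-diffuse $g$,
$$
\Delta:=\int_{\{k*g\,\ge\,Ae^{-\sqrt d}\}}|(\varphi k)*g|\ \le\ C_0\,\varepsilon^\gamma.
$$
\end{definition}

\begin{theorem}\label{reduction}
If $(\R^d,\|\cdot\|)$ has the cancellation property with constants $C_0$ and $\gamma$, then $\Lambda(\R^d,\|\cdot\|)\le C(1+C_0/\gamma)\,d$, where $C$ is absolute.
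\end{theorem}

\begin{proof}
Write $h_t(z):=e^{-td}h(e^{-t}z)$ and $L:=\log d$. Given $0\le f\in L^1$, set $u(t,x):=k_t*f(x)$. This function is continuously differentiable in $t$, with $\partial_tu=d\,(\varphi k)_t*f$. Since $M_{[1,d]}f\le4\sup_{0\le t\le L}u(t,\cdot)$, by (\ref{NT}) and homogeneity it is enough to estimate the measure of
$$
O:=\Big\{x:\sup_{0\le t\le L}u(t,x)>2\Big\}.
$$
Let $D_t:=\{x:1\le u(t,x)\le2\}$, so $|D_t|\le\|f\|_1$. If $x\in O$ and $u(0,x)<1$, then $\int_0^L\1_{D_t}(x)|\partial_tu(t,x)|\,dt\ge1$. Hence
\begin{equation}\label{cross}
|O|\le\|f\|_1+d\,I,\qquad\text{where}\quad I:=\int_0^L\int_{D_t}|(\varphi k)_t*f|\,dx\,dt.
\end{equation}

We bound $I$ using a variant of the Calder\'on-Zygmund decomposition. For $0\le t\le L$, let
$$
P_t(y):=\int_0^t\int_{D_s}k_s(x-y)\,dx\,ds.
$$
This is a nondecreasing, $1$-Lipschitz function of $t$. Let $\tau(y)$ be the first $t$ with $P_t(y)=1$, and set $\tau(y)=\infty$ if there is none. For each $t\in[0,L]$ we have $f=\sum_{0\le m\le L}f_{t,m}$, where
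$$
f_{t,0}:=f\1_{\{\tau>t-1\}},\qquad f_{t,m}:=f\1_{\{t-m-1<\tau\le t-m\}}\quad(m\ge1).
$$
The contribution of $m=0$ to $I$ is at most
$$
\int_0^L\int_{D_t}k_t*f_{t,0}\,dx\,dt=\int f(y)\,P_{\min\{L,\tau(y)+1\}}(y)\,dy\le2\|f\|_1.
$$

Next, fix $t$ and $m\ge1$ with $\kappa:=\|f_{t,m}\|_1>0$. Let $Y$ have density $f_{t,m}/\kappa$, and given $Y=y$, let $Y+H$ have the probability density
$$
x\mapsto\int_0^{\tau(y)}\1_{D_s}(x)\,k_s(x-y)\,ds.
$$
Then the density of $Y+H$ is at most $\kappa^{-1}\int_0^L\1_{D_s}(x)u(s,x)\,ds\le2L/\kappa$, and for every norm $N$,
$$
\E(N(H)\mid Y)\le\int_0^{t-m}e^s\,\E N(Z)\,ds\le e^{t-m}\,\E N(Z).
$$
So the density of $e^{-t}Y$ is $(2Le^{td}/\kappa,\varepsilon_m)$-diffuse, with $\varepsilon_m:=\max\{e^{-m},d^{-1/2}\}$. Applying the cancellation property and undoing the dilation, we get
$$
\int_{\{k_t*f_{t,m}\,\ge\,2Le^{-\sqrt d}\}}|(\varphi k)_t*f_{t,m}|\le C_0\,\varepsilon_m^\gamma\|f_{t,m}\|_1.
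$$
Since $|\varphi|\le1$, the integral over the rest of $D_t$ is at most $2Le^{-\sqrt d}\|f\|_1$. Finally, $\int_0^L\|f_{t,m}\|_1\,dt\le\|f\|_1$ for each $m\ge1$, so
$$
I\le\Big(2+C_0\sum_{1\le m\le L}\varepsilon_m^\gamma+2L^3e^{-\sqrt d}\Big)\|f\|_1.
$$
The sum is at most $\sum_{m\ge1}e^{-\gamma m}+Le^{-\gamma L/2}\le2/\gamma$, and the result follows from (\ref{cross}).
\end{proof}

Next we present two lemmas, valid for every norm, that will be used to verify the cancellation property. Fix $\varepsilon\in[d^{-1/2},1]$ and an $(A,\varepsilon)$-diffuse density $g$. Let $(Y,H)$ be as in Definition \ref{diffuse}, and take $Z$ independent of $(Y,H)$. Then $X:=Y+Z$ has density $v:=k*g>0$. Conditional expectation given $X=x$ is denoted by
$$
\E_x\Psi(Z,H):=\frac{1}{v(x)}\,\E\big[\Psi(x-Y,H)\,k(x-Y)\big].
$$
In particular, $v(x)\E_xh(Z)=(hk)*g(x)$, and conditioning on $Y$ gives
\begin{equation}\label{H}
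\E_xN(H)\le\varepsilon\,\E N(Z)
\end{equation}
for every norm $N$ and every $x$. We also use the cutoff
$$
\chi:=\min\left\{1,\big(2+d^{-1/2}\log(v/A)\big)_+\right\},
$$
which equals $1$ where $v\ge Ae^{-\sqrt d}$, and vanishes where $v\le Ae^{-2\sqrt d}$. Since $\nabla\log v(x)=-\E_x\nabla W(Z)$ and $d^{-1/2}\le\varepsilon$, the function $\chi$ is Lipschitz, and for almost every $x$,
\begin{equation}\label{chi}
|\xi\cdot\nabla\chi(x)|\le\varepsilon\,\E_x|\xi\cdot\nabla W(Z)|\qquad\text{for all }\xi\in\R^d.
\end{equation}

The first lemma is a form of the Gibbs variational inequality.

\begin{lemma}\label{entropy}
If $\chi(x)>0$, then for every bounded Borel function $\psi$,
$$
\E_x\psi(Z-H)\le\log\E e^{\psi(Z)}+6\varepsilon d.
$$
\end{lemma}

\begin{proof}
Since the density of $Y+H$ is bounded by $A$,
$$
\E_xe^{\psi(Z-H)-W(Z-H)+W(Z)}=\frac{\E\big[(e^\psi k)(x-Y-H)\big]}{v(x)}\le e^{2\sqrt d}\,\E e^{\psi(Z)}.
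$$
Apply Jensen's inequality, and note that $2\sqrt d\le2\varepsilon d$, while by (\ref{mom}) and (\ref{H}),
$\E_x|W(Z-H)-W(Z)|\le2d\,\E_x\|H\|\le4\varepsilon d$.
\end{proof}

The second lemma uses the fact that the derivative with respect to the radius is a divergence, a familiar device in the $L^p$ theory (cf. \cite{Mu}).

\begin{lemma}\label{parts}
Let $\eta:\R^d\to\R^d$ be Lipschitz, and set $b(x):=\E_x\eta(Z)$. Then
$$
d\,\Delta^2\le\E\big[(3\chi(X)+\varepsilon)\,|b(X)\cdot\nabla W(Z)|\big]+\big\|\dv\big((z-\eta)k\big)\big\|_1.
$$
\end{lemma}

\begin{proof}
Let $F(x):=\E_x\varphi(Z)$, so $|F|\le1$ and $(\varphi k)*g=vF$. By the Cauchy-Schwarz inequality, $\Delta^2\le\int\chi F^2v$. From (\ref{der}) we get
$$
\nabla F(x)=\E_x\left[\left(F(x)-\frac{V(Z)-2}{V(Z)+1}\right)\nabla W(Z)\right],
$$
where the factor in parentheses has absolute value at most $3$. Thus $\chi F$ is bounded and Lipschitz, and by (\ref{chi}), for almost every $x$,
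$$
|b(x)\cdot\nabla(\chi F)(x)|\le(3\chi(x)+\varepsilon)\,\E_x|b(x)\cdot\nabla W(Z)|.
$$
Again by (\ref{der}),
$$
d\,vF=-\dv(vb)-\dv\big((z-\eta)k\big)*g.
$$
Multiply this identity by $\chi F$ and integrate. Since $vb=(\eta k)*g$ and its first derivatives are integrable, we may integrate by parts in the first term on the right, and the result follows.
\end{proof}

\section{Consequences for unconditional and uniformly convex norms}

By Theorem \ref{reduction}, the two theorems in this section imply Theorem \ref{main}. We keep the preceding notation. In the uniformly convex case, the conditional barycenter $b$ is small in norm, and this suffices.

\begin{theorem}\label{uc}
A norm that is uniformly convex of power type $s$ with constant $a$ has the cancellation property, with $\gamma=1/(2s+2)$ and with $C_0$ depending only on $a$.
\end{theorem}

\begin{proof}
Let $\ell$ be a linear functional of norm one, and let $0<t\le1$. We first recall the concentration estimate of \cite{GrMi}, following the proof in \cite{ArBaVi}. If $S:=B\cap\{\ell\ge t\}$, then $(S+(-S))/2\subset(1-at^s)B$, so the Brunn-Minkowski inequality yields $|S|\le e^{-adt^s}|B|$. Since $\PP(R>2)\le2^{1-d}$, we obtain
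$$
\PP(\ell(Z)\ge2t)\le2^{1-d}+e^{-adt^s}\le3e^{-adt^s}.
$$
Suppose that $\chi(x)>0$. Lemma \ref{entropy} with $\psi=adt^s\1_{\{\ell\ge2t\}}$ gives
$$
\E_x\1_{\{\ell(Z-H)\ge2t\}}\le\frac{\log4+6\varepsilon d}{adt^s}\le\frac{7\varepsilon}{at^s}.
$$
Now $\ell(Z)\1_{\{\|Z\|\le2\}}\le2t+\|H\|+2\cdot\1_{\{\ell(Z-H)\ge2t\}}$. As $\ell$ is arbitrary,
$$
\big\|\E_x[Z\1_{\{\|Z\|\le2\}}]\big\|\le2t+2\varepsilon+\frac{14\varepsilon}{at^s}.
$$
Also, $\E[\|Z\|\1_{\{\|Z\|>2\}}]\le2^{2-d}\le\varepsilon$. Taking $\eta(z)=z$ and $t=\varepsilon^{1/(s+1)}$, we conclude that $\E[\chi(X)\|b(X)\|]\le(5+14/a)t$, while $\E\|b(X)\|\le2$. Since $|b\cdot\nabla W|\le2d\|b\|$, Lemma \ref{parts} shows that $\Delta^2\le6(5+14/a)t+4\varepsilon$.
\end{proof}

For cubes this argument breaks down, since a single coordinate can make $\|b\|$ large. For unconditional norms we show instead that most coordinates of $b$ are small. A second integration by parts then proves that $\nabla W(Z)$ does not concentrate on the remaining ones.

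\begin{theorem}\label{unc}
Every unconditional norm has the cancellation property, with $C_0=8$ and $\gamma=1/36$.
\end{theorem}

\begin{proof}
We use coordinates in which changes of sign are isometries. Then the norm is an even convex function of each coordinate, so
\begin{equation}\label{sign}
z_j\,\partial_jW(z)\ge0\qquad\text{almost everywhere.}
\end{equation}
The density $\rho_j$ of $U_j$ is even and log-concave, and by rescaling each coordinate we may assume that $\rho_j(0)=1$.

We begin with some one dimensional estimates. The tail $G(w):=\PP(|U_j|>w)$ is log-concave on $[0,\infty)$, with $G(0)=1$ and $G'(0)=-2$. Hence $G(w)\le e^{-2w}$, and $\rho_j=-G'/2\ge G\ge1-2w$ for almost every $w>0$. The density of $Z_j$ is $p_j(w)=\E[R^{-1}\rho_j(w/R)]$, so by (\ref{mom}), $p_j(0)\le1$ and $p_j(0)-p_j(w)\le2w$. By (\ref{sign}), the integral of $|\partial_jk|$ over $\{|z_j|\le w\}$ equals $2(p_j(0)-p_j(w))$. Therefore
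\begin{equation}\label{oned}
\E|Z_j|\le1,\qquad\E|\partial_jW(Z)|\le2,\qquad\E\big[|\partial_jW(Z)|\1_{\{|Z_j|\le w\}}\big]\le4w.
\end{equation}

Let $0<w,\delta\le1\le T$ be parameters to be chosen below. Define $\eta_j(z):=\max\{-T,\min\{z_j,T\}\}$ and $b_j(x):=\E_x\eta_j(Z)$, and let $\sigma_j(x)$ be the sign of $b_j(x)$. By (\ref{sign}) and an integration by parts,
\begin{equation}\label{tail}
\big\|\partial_j\big((z_j-\eta_j)k\big)\big\|_1\le\PP(|Z_j|>T)-\int(z_j-\eta_j)\,\partial_jk=2\,\PP(|Z_j|>T)\le\frac2T.
\end{equation}

Next we show that most coordinates of $b$ are small. Fix $x$ with $\chi(x)>0$, and let $\psi:=\theta\sum_j\sigma_j(x)\eta_j$, where $\theta:=\sqrt\varepsilon/T$. Given $|Z_1|,\dots,|Z_d|$, the signs of the $Z_j$ are independent and uniformly distributed, so $\log\E e^{\psi(Z)}\le d\theta^2T^2/2=\varepsilon d/2$. By Lemma \ref{entropy}, and by (\ref{H}) for the $\ell_1$ norm,
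$$
\sum_j|b_j(x)|\le\frac1\theta\,\E_x\psi(Z-H)+\E_x\sum_j|H_j|\le\frac{7\varepsilon d}{\theta}+\varepsilon d\le8dT\sqrt\varepsilon.
$$
Setting $S_j:=\{|b_j|>\delta\}$ and $\pi_j:=\E[(\chi\1_{S_j})(X)]$, we get
\begin{equation}\label{few}
\frac1d\sum_j\pi_j\le\frac{8T\sqrt\varepsilon}{\delta}.
\end{equation}

To handle the sets $S_j$, consider
$$
\Phi_j:=(vb_j-\delta v)_+-(-vb_j-\delta v)_+.
$$
Since $v$ and $vb_j=(\eta_jk)*g$ are integrable together with their first derivatives, the same is true of $\Phi_j$, and almost everywhere
$$
\partial_j\Phi_j(x)=\1_{S_j}(x)\,v(x)\,\E_x\big[\1_{\{|Z_j|<T\}}-\eta_j(Z)\partial_jW(Z)+\delta\sigma_j(x)\partial_jW(Z)\big].
$$
As $|\Phi_j|\le Tv$, by (\ref{chi}) and (\ref{oned}) we have
$$
\left|\int\chi\,\partial_j\Phi_j\right|=\left|\int\Phi_j\,\partial_j\chi\right|\le2T\varepsilon.
$$
The point is that $\eta_j\partial_jW=|\eta_j||\partial_jW|$, by (\ref{sign}). So the last two formulas yield
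\begin{equation}\label{flux}
\E\big[(\chi\1_{S_j})(X)\,|\eta_j(Z)|\,|\partial_jW(Z)|\big]\le\pi_j+2\delta+2T\varepsilon.
\end{equation}

Finally, since $|b_j|\le T$ and $w\le T$,
$$
|b_j(X)|\le\delta+T\1_{\{|Z_j|\le w\}}+\frac Tw\1_{S_j}(X)\,|\eta_j(Z)|.
$$
Combining this with (\ref{oned}), (\ref{few}) and (\ref{flux}), we obtain
$$
\frac1d\sum_j\E\big[\chi(X)|b_j(X)||\partial_jW(Z)|\big]\le2\delta+4Tw+\frac Tw\left(\frac{8T\sqrt\varepsilon}{\delta}+2\delta+2T\varepsilon\right).
$$
Let $\beta:=\varepsilon^{1/18}$, and choose $T=1/\beta$, $w=\beta^2$, $\delta=\beta^4$. Then the right hand side is at most $18\beta$. By Lemma \ref{parts}, (\ref{oned}) and (\ref{tail}),
$$
\Delta^2\le54\beta+2T\varepsilon+2/T\le58\beta,
$$
so $\Delta\le8\varepsilon^{1/36}$.
\end{proof}

\begin{question}\label{quest}
Does every norm have the cancellation property, with absolute constants? By Theorem \ref{reduction}, this would give $\Lambda=O(d)$ in complete generality. Lemmas \ref{entropy} and \ref{parts} hold for all norms, but we have no substitute for (\ref{sign}).
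\end{question}

\section{Polynomial growth for $\ell_q$ balls}

This section is independent of the preceding two, and uses its own notation. Fix $q\in(2,\infty)$ and an integer $p\ge3$; constants may depend on both. Write $\Lambda_d:=\Lambda(\R^d,\|\cdot\|_q)$. In any dimension, let $\zeta$ be a random vector whose coordinates are independent, with density proportional to $e^{-|t|^q}$, and set
$$
K_rf(x):=\E f(x+r\zeta).
$$
By a torus we mean a finite product of circles $\R/a_i\mathbb{Z}$, with its uniform probability measure $\nu$. Functions on a torus are regarded as periodic functions. As in \cite{Al1}, it is enough to work with periodic examples.

\begin{lemma}\label{periodic}
Let $f\ge0$ be continuous on a torus of dimension at most $d$, and let $\mathcal R\subset(0,\infty)$ be finite. Then for every $t>0$,
$$
\nu\Big\{\max_{r\in\mathcal R}K_rf>t\Big\}\le\frac{\Lambda_d}{t}\int f\,d\nu.
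$$
\end{lemma}

\begin{proof}
Adding variables if needed, we regard $f$ as a function on $\R^d$. The density of $\zeta$ is a decreasing function of $\|\cdot\|_q$, hence an average of normalized indicator functions of balls. Thus $K_rh\le Mh$ for every $h\ge0$. Let $0<t'<t$ and $h:=f\1_{[-S,S]^d}$. For $S$ large and all $r\in\mathcal R$, we have $K_rh\ge K_rf-(t-t')$ on $[-S+\sqrt S,S-\sqrt S]^d$. Apply the weak type inequality to $h$ at height $t'$, divide by $(2S)^d$, and let first $S\to\infty$ and then $t'\to t$.
\end{proof}

The hypothesis $q>2$ is used only in the next lemma. It provides a function whose averages move with the radius, while their $L^2$ norm stays almost constant.

\begin{lemma}\label{poly}
There exist a torus $\mathbb T$, a real trigonometric polynomial $g$ on $\mathbb T$, and constants $D,c>0$, such that $|g|\le1$, some translate of $g$ equals $-g$, and for $r,s$ near $1$, the functions $g_r:=K_rg$ satisfy
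$$
D\int g_r^2\,d\nu=1+O(|r-1|^{p+1}),\qquad D\int(g_r-g_s)^2\,d\nu\ge c\,(r-s)^2.
$$
\end{lemma}

\begin{proof}
The function $\phi(\xi):=\E\cos(\xi\zeta_1)$ is even and entire, and on $\R$ it is integrable and vanishes at infinity. It takes negative values, for otherwise $e^{-|t|^q}=1-o(t^2)$ would be the characteristic function of a nondegenerate distribution with variance zero. So $\phi$ attains a negative minimum at some $\xi_0>0$, and $h(t):=(\phi(\xi_0e^t)/\phi(\xi_0))^2$ has a local maximum at $0$. Thus $h(t)=1-at^{2b}+O(|t|^{2b+1})$ for some $a>0$ and some integer $b\ge1$. As $j\to\infty$,
\begin{equation}\label{limit}
h(j^{-1/(2b)}t)^j\to e^{-at^{2b}}
\end{equation}
locally uniformly on $\mathbb C$, so all derivatives converge as well.

We claim that $0$ is an interior point of the convex hull of the vectors
$$
\big((h^j)'(t),\dots,(h^j)^{(p)}(t)\big)\in\R^p,\qquad j\ge1,\ t\in\R.
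$$
If not, there are $1\le i\le p$ and $c_1,\dots,c_i$, with $c_i\ne0$, such that $\sum_{l=1}^ic_l(h^j)^{(l)}\ge0$ on $\R$ for all $j$. Evaluating at $j^{-1/(2b)}t$, dividing by $j^{i/(2b)}$, and using (\ref{limit}), we find that the $i$-th derivative of $e^{-at^{2b}}$ does not change sign. This is impossible, since it has integral zero and does not vanish identically.

By the claim, $0$ is a linear combination, with positive weights $w_i$, of finitely many of these vectors, at least one of which has nonzero first coordinate. Let $(j_i,t_i)$ be the corresponding parameters, and let $\xi_i:=\xi_0e^{t_i}$. Using separate variables $x_{i,l}$, of period $2\pi/\xi_i$, define
$$
g(x):=\sum_i\frac{\sqrt{w_i}}{\phi(\xi_0)^{j_i}}\cos\big(\xi_i(x_{i,1}+\dots+x_{i,j_i})\big).
$$
Multiplying all the weights by a small constant, we get $|g|\le1$. Translating each $x_{i,1}$ by $\pi/\xi_i$ changes the sign of $g$. The terms of $g$ are orthogonal, and $K_r$ multiplies the $i$-th one by $\phi(r\xi_i)^{j_i}$. Hence
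$$
\int g_r^2\,d\nu=\frac12\sum_iw_i\,h^{j_i}(t_i+\log r),
$$
and the first $p$ derivatives of this function vanish at $r=1$. For an index $i$ with $(h^{j_i})'(t_i)\ne0$, both $\phi(r\xi_i)^{j_i}$ and its derivative are nonzero at $r=1$. Both estimates follow, with $D:=(\int g_1^2\,d\nu)^{-1}$.
\end{proof}

Since $K_r$ commutes with translations, $\int g_r\,d\nu=\int g_r^2g_s\,d\nu=0$ for all $r$ and $s$. Let $m$ be a large integer, and set
$$
n:=32m^3,\qquad\rho:=\left(1-\frac2m\right)\frac Dn,\qquad\lambda(r,s):=n\rho\int g_rg_s\,d\nu.
$$
Let $\mathcal R$ be a maximal subset of $[1,1+m^{-1/p}]$ with mutual distances at least $(40/(cm))^{1/2}$. For $m$ large enough, its cardinality $J$ satisfies $c'm^{1/2-1/p}\le J\le m$, where $c'>0$ is a constant. Furthermore, by Lemma \ref{poly} and the identity $2g_rg_s=g_r^2+g_s^2-(g_r-g_s)^2$, for distinct $r,s\in\mathcal R$ we have
\begin{equation}\label{critical}
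1-\frac3m\le\lambda(r,r)\le1-\frac1m,\qquad0\le\lambda(r,s)\le1-\frac{10}m.
\end{equation}

To each edge $e=\{a,b\}$ of the complete graph on $\{1,\dots,n\}$ we attach a point $x_e$, uniformly distributed on $\mathbb T$, and a variable $\omega_e\in\{0,1\}$ with mean $\rho$, all of them independent. On the resulting probability space $(\Omega,\PP)$, define
$$
u_r:=2^{-n}\sum_{\sigma\in\{-1,1\}^n}\ \prod_{e=\{a,b\}}\big(1+\omega_e\,\sigma_a\sigma_b\,g_r(x_e)\big).
$$
Each of these products is a probability density on $\Omega$, and hence so is $u_r$.

\begin{lemma}\label{cycles}
There is an absolute constant $c_0>0$ such that for $m$ large and all distinct $r,s\in\mathcal R$,
$$
\E u_r^2\le\sqrt m,\qquad\E\sqrt{u_ru_s}\le1-c_0.
$$
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(r,r)$, and let $\Gamma$ be a standard gaussian variable. Expanding the square and integrating over each edge, we get
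\begin{align*}
\E u_r^2&=2^{-n}\sum_\sigma\prod_{\{a,b\}}\Big(1+\frac\lambda n\sigma_a\sigma_b\Big)
\le2^{-n}\sum_\sigma\exp\Big(\frac{\lambda}{2n}\big(\textstyle\sum_a\sigma_a\big)^2\Big)\\
&=\E\cosh^n\big(\Gamma\sqrt{\lambda/n}\big)\le\E e^{\lambda\Gamma^2/2}=(1-\lambda)^{-1/2}\le\sqrt m.
\end{align*}

To separate $u_r$ from $u_s$ we count long cycles. Set $y_e:=\omega_eg_r(x_e)$ and
$$
T:=\sum_C\prod_{e\in C}y_e,
$$
where $C$ runs over the cycles of the complete graph, regarded as sets of edges, with $m<|C|\le2m$. Let $t\in\{r,s\}$. With respect to the product density corresponding to a given $\sigma$ in the definition of $u_t$, the variables $y_e$ are independent, with mean $\sigma_a\sigma_b\lambda(r,t)/n$ and second moment $\lambda(r,r)/n$. The signs cancel along each cycle, so
$$
\E[Tu_t]=\sum_Cn^{-|C|}\lambda(r,t)^{|C|}.
$$
For $m<j\le2m$, the number $n(n-1)\cdots(n-j+1)/(2j)$ of cycles of length $j$ lies between $n^j/(4j)$ and $n^j/(2j)$. Hence $S:=\sum_Cn^{-|C|}$ satisfies $1/8\le S\le1/2$. By (\ref{critical}), for $m$ large,
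\begin{equation}\label{gap}
\E[T(u_r-u_s)]\ge(e^{-7}-e^{-10})/8=:c_1.
\end{equation}

The first two moments of each $y_e$ are at most $1/n$ in absolute value, so
$$
\E[T^2u_t]\le\sum_{C,C'}n^{-|C\cup C'|}.
$$
Pairs with no common edge contribute at most $S^2$, and pairs with $C=C'$ contribute $S$. In any other pair, the common edges form $i\ge1$ vertex disjoint paths. If these have $l$ edges in total, then they have $l+i$ vertices. Given $C$ and $i$, the paths can be chosen in at most $(2m)^{2i}$ ways, and the length $j$ of $C'$ in $m$ ways. List the vertices of $C'$ starting along the first path. There are at most $(4m)^{i-1}$ choices for the positions and directions of the other paths, and at most $n^{j-l-i}$ for the remaining vertices. Since $|C\cup C'|=|C|+j-l$, these pairs contribute at most
$$
S\sum_{i\ge1}m\,(2m)^{2i}(4m)^{i-1}n^{-i}=\frac S4\sum_{i\ge1}\left(\frac{16m^3}{n}\right)^i=\frac S4.
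$$
Thus $\E[T^2u_t]\le1$ for $t\in\{r,s\}$. By (\ref{gap}) and the Cauchy-Schwarz inequality,
$$
c_1\le\big\|T(\sqrt{u_r}+\sqrt{u_s})\big\|_2\,\big\|\sqrt{u_r}-\sqrt{u_s}\big\|_2\le2\big(2-2\,\E\sqrt{u_ru_s}\big)^{1/2},
$$
so we can take $c_0=c_1^2/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $N$ be the least integer with $(1-c_0)^N\le1/(4m)$, so $N=O(\log m)$. We work on $\Omega^N$, with the product measure, again denoted by $\PP$. Let $U_r$ be the $N$-fold tensor product of $u_r$, let $U^*:=\max_{r\in\mathcal R}U_r$, and set $d\PP_r:=U_r\,d\PP$. Denote by $G$ the event that at most $4NDn$ of the variables $\omega_e$, over all $N$ factors, equal $1$. Suppose that
\begin{equation}\label{dimension}
d\ge4NDn\dim\mathbb T.
\end{equation}

Fix values $\omega$ of all the $\omega_e$ for which $G$ holds. Let $f_\omega$ be the function of the points $x_e$ with $\omega_e=1$, defined like $U_r$ but with $g$ in place of $g_r$. It is nonnegative, has mean $1$, and depends on at most $d$ real variables. Different edges use different variables, so $U_r(\omega,\cdot)=K_rf_\omega$. Applying Lemma \ref{periodic} and averaging over $\omega$, we get
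\begin{equation}\label{weak}
\PP(G\cap\{U^*>t\})\le\Lambda_d/t\qquad\text{for all }t>0.
\end{equation}

Now consider the pairwise disjoint events
$$
\Omega_r:=G\cap\{1/8<U_r\le8m^{N/2}\}\cap\{U_r>U_s\text{ for all }s\in\mathcal R\setminus\{r\}\}.
$$
The variables $\omega_e$ have the same joint law under $\PP_r$ and $\PP$, and their sum has mean at most $NDn/2$, so $\PP_r(G^c)\le1/8$. Clearly $\PP_r(U_r\le1/8)\le1/8$. By Lemma \ref{cycles}, for $s\ne r$,
$$
\PP_r(U_r>8m^{N/2})\le\frac{\E U_r^2}{8m^{N/2}}\le\frac18,\qquad
\PP_r(U_s\ge U_r)\le\E\sqrt{U_rU_s}\le\frac1{4m}.
$$
Since $J\le m$, it follows that $\PP_r(\Omega_r)\ge3/8$. Cover $(1/8,8m^{N/2}]$ with at most $7+N\log_2m$ intervals of the form $(t,2t]$. Then (\ref{weak}) yields
$$
\frac{3J}8\le\sum_{r\in\mathcal R}\E[U_r\1_{\Omega_r}]\le\E\big[U^*\1_G\1_{\{1/8<U^*\le8m^{N/2}\}}\big]\le2(7+N\log_2m)\,\Lambda_d.
$$

Given a large $d$, we can choose $m$ comparable to $(d/\log d)^{1/3}$ so that (\ref{dimension}) holds. Recalling that $J\ge c'm^{1/2-1/p}$, we conclude that for some constant $c''>0$,
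$$
\Lambda_d\ge c''\,d^{\frac16-\frac1{3p}}(\log d)^{-3}.
$$
Choose $p$ with $1/6-1/(3p)>\alpha$. Since $\Lambda_d\ge1$ always, the finitely many remaining dimensions only affect the constant.
\end{proof}

\begin{remark}
For $1\le q\le2$, the function $e^{-|t|^q}$ is a mixture of centered gaussians. Its Fourier transform is then positive, with strictly negative derivative on $(0,\infty)$, so Lemma \ref{poly} fails. Thus, the construction works exactly when $q>2$, and it says nothing about euclidean balls.
\end{remark}

\end{document}
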